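\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}

\title{Local uniformization of arithmetic schemes in transcendence defect two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14E15, 13A18; Secondary: 14B05, 14G45}
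\keywords{Local uniformization, Mac Lane valuation, weighted blowup, tilting}

\begin{document}
\begin{abstract}
Let $X$ be an integral scheme, flat and of finite type over $\Z$ or over a complete discrete valuation ring of mixed characteristic with perfect residue field. We prove that a valuation centered on $X$ admits local uniformization if its transcendence defect is at most two. The dimension of $X$ and the residue characteristic are arbitrary. The proof uses a two-variable analogue of Mac Lane's augmentation of valuations, together with tilting.
\end{abstract}
\maketitle

\section{Introduction}
Let $W$ be an excellent discrete valuation ring with uniformizer a prime number $p$, perfect residue field $k$, and fraction field $K$. The main examples are $\Z_{(p)}$ and the Witt ring of $k$. Let $F/K$ be a finitely generated field extension, and let $v$ be a valuation of $F$ dominating $W$, with value group $\Gamma$ and residue field $Fv$. A \emph{model} is a local $W$-algebra, essentially of finite type, that has fraction field $F$ and is dominated by $v$. The \emph{transcendence defect} of $v$ is the nonnegative integer
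\[
\delta=1+\trdeg(F/K)-r-\trdeg(Fv/k),\qquad\text{where } r=\dim_\Q(\Gamma\otimes\Q).
\]
We prove the following theorem. Theorem~\ref{Tmixed} is a version that also makes given functions monomial.

\begin{theorem}\label{Tintro}
If $\delta\le2$, then every model is dominated by a regular model.
\end{theorem}

\begin{corollary}\label{Cfour}
Suppose $\trdeg(F/K)=3$, so that $F$ is the function field of an arithmetic fourfold. Then $v$ admits local uniformization, except possibly when $\Gamma$ embeds in $\Q$ and $Fv$ is algebraic over $k$.
\end{corollary}

\begin{remark}
Theorem~\ref{Tintro} does not settle local uniformization in general, and the case left out of Corollary~\ref{Cfour} is not treated here. The transcendence defect should not be confused with the Ostrowski defect of finite extensions, on which we make no assumption.
\end{remark}

Obus and Srinivasan \cite{OS} use the valuations of Mac Lane \cite{Mac} to resolve divisors on $\mathbb P^1$ over a discrete valuation ring, in order to construct regular models of its covers. Such a valuation is built by choosing a coordinate and raising its weight for as long as possible. On an arithmetic surface there is one such coordinate. For a valuation of rank one on a scheme of any dimension there are $\delta$ of them, and the other $r$ parameters can be handled torically.

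Local uniformization is due to Zariski \cite{Zar} in residue characteristic zero. Knaf and Kuhlmann \cite{KK} treat $\delta=0$, with some extra hypotheses in the arithmetic case. Cossart and Piltant \cite{CP19} resolve all quasi-excellent threefolds. For valuations of rank one this is the range $r+\delta\le3$, and Theorem~\ref{Tintro} removes the bound on $r$. Other results assume that there is no Ostrowski defect \cite{CM,SS}, or enlarge the function field \cite{Tem}. Resolution over fields of characteristic large compared with the dimension is announced in \cite{JS}.

The proof has two main ideas. First, we blow up with weights, take the weights as large as $v$ and the given function allow, and keep the resulting torus action until the end. The function then becomes a polynomial in two variables with known top part. A degree count shows that its singularity improves, even at inseparable points. This gives the analogue of Theorem~\ref{Tintro} in characteristic $p$. Second, we write $F$ as the function field of a hypersurface $p=ut^a$ in a scheme whose Jacobian has value much smaller than $v(p)$. We uniformize the fiber $p=0$ of this scheme at a generic point of a polydisc around the tilt of $v$. The polydisc forces the resulting chart to have a Jacobian of small value as well, and this lets us lift it.

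Weighted blowups as a method of resolution come from \cite{ATW}, and their graded form from \cite{Wlo}; see \cite{AQS} for plane curves in any characteristic. Our choice of coordinates follows Hironaka \cite{Hir}. The normal form for functions modulo $p$th powers is Giraud's \cite{Gir}, and our first invariant is a version of the differential multiplicity of \cite{CP19}. The reduction to $p$th roots is Temkin's \cite{Tem}. Comparing the two characteristics through truncated valuation rings goes back to Krasner and Deligne \cite{Del}, and we use tilting as in \cite{Sch}.

\subsection{Outline of the paper}
In \S\ref{Scharts} we define charts and their blowups. In \S\ref{Spoly} we carry out the degree count. In \S\ref{Smono} we deduce monomialization on a chart, and uniformization in characteristic $p$. In \S\ref{Smixed} we pass to mixed characteristic and prove Theorem~\ref{Tintro}.

\section*{Notation and conventions}
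In \S\S\ref{Scharts}--\ref{Smono} we also allow $W=K=k$, in which case the summand $1$ is dropped from the definition of $\delta$. Until \S\ref{Sfinal}, the valuation $v$ is nontrivial and real valued. We write $V$ for its ring, $V^h\subset F^h$ for the henselization, and $\Lambda=\Gamma\otimes\Q$. A \emph{monomial} in elements $t_i$ of a ring is a unit times a product of powers of the $t_i$; a \emph{Laurent monomial} may have negative exponents.

By the dimension formula, a model has dimension at least $r+\delta$, with equality if and only if $Fv$ is algebraic over its residue field. We often use \emph{Perron's lemma}: given finitely many positive elements of a finitely generated subgroup of $\mathbb R$, the subgroup has a basis of positive elements in which they have strictly positive coordinates.

\section{Charts}\label{Scharts}

\subsection{Definitions}
Let $M=\Z^n$, and let $F[M]$ be the Laurent polynomial ring, graded by $M$. Extend $v$ monomially to $F(M)$, giving the variables values in $\Lambda$. This changes neither $r$ nor $\delta$.

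\begin{defn}
Let $A\subset F[M]$ be obtained from a finitely generated graded $W$-algebra with fraction field $F(M)$, on which $v\ge0$, by inverting the homogeneous elements of value $0$. We call $A$ a \emph{graded chart} of $F$ if the center $\m$ of $v$ is generated by homogeneous elements $t_1,\dots,t_r,x_1,\dots,x_\delta$, where the $v(t_i)$ form a basis of $\Lambda$. If $M=0$, we call $A$ a \emph{chart}.
\end{defn}

By the dimension formula, $A_\m$ is regular and the residue field of $F(M)$ is algebraic over $\kappa=\Frac(A/\m)$. So the degrees of the homogeneous units form a subgroup of finite index in $M$. A chart is in particular a regular model.

\subsection{Blowups}
\begin{lemma}\label{Lblowup}
Let $A$ be a graded chart, and let $\alpha_j\in\Lambda$ satisfy $0\le\alpha_j\le v(x_j)$. Let $w$ be the monomial valuation with $w(t_i)=v(t_i)$ and $w(x_j)=\alpha_j$. Let $\Sigma$ be a finite set of nonzero homogeneous elements of $A$. There is a graded chart $A'\supset A$, with first $r$ parameters $t'_i$, such that:
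\begin{enumerate}[\upshape(i)]
\item each $t_i$ is a monomial in the $t'_i$;
\item $A'/(t')$ is a localization of $(\gr_wA)[T_1^{-1},\dots,T_r^{-1}]$, where $T_i=\ini_w(t_i)$;
\item each $f\in\Sigma$ equals $t'^{\,pe}f'$, where $v(t'^{\,pe})=w(f)$ and $f'\in A'$ reduces to $\ini_w(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write each $f\in\Sigma$ as an $A$-linear combination of monomials in $t,x$ of weight at least $w(f)$. By Perron's lemma, $\Lambda$ has a positive basis $\gamma_i$ such that $\sum p\mathbb N\gamma_i$ contains the $v(t_i)$, the $\alpha_j$, the $w(f)$, and the excess over $w(f)$ of the weight of each of these monomials. Enlarge $M$ by new variables $t'_i$ of value $\gamma_i$. Let $B$ be the quotient of $A[t',T^{\pm1},x']$ by the relations
\[
t_i=T_it'^{\,a_i},\quad x_j=x'_jt'^{\,b_j},\qquad\text{where } v(t'^{\,a_i})=v(t_i),\quad v(t'^{\,b_j})=\alpha_j .
\]
At the center of $v$, these relations and the $t'_i$ are part of a regular system of parameters. So $B$ is regular there, and $B/(t')=(\gr_wA)[T^{-1}]$. Inverting the $t'_i$ turns $B$ into $A[t^{-1},t'^{\pm1}]$. Hence the graded localization $A'$ of $B$ at the center is a subring of $F[M\oplus\Z^r]$. Its residue field contains $\kappa(T)$, so its center has height $r+\delta$. Thus $A'$ is a graded chart, and (i)--(iii) hold by construction.
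\end{proof}

\begin{lemma}\label{Ltoric}
Let $S$ be a regular local ring with a local homomorphism to $V^h$. Let $z_1,\dots,z_n$ be part of a regular system of parameters, with finite values spanning $\Lambda$. Let $L_0$ be the group of products $z^a$, $a\in\Z^n$, of value $0$. Fix finitely many products $z^a$ of positive value. Then $S\to V^h$ factors through a birational regular local ring $S'$, essentially of finite type over $S$, having regular parameters $s_1,\dots,s_r$ whose values form a basis of $\Lambda$, such that the fixed products are monomials in the $s_i$ and $S'/(s)$ is a localization of $(S/(z))[L_0]$.
\end{lemma}
\begin{proof}
By Perron's lemma, choose a positive basis $s_i$ of a complement of $L_0$ in which the $z_j$ and the fixed products have positive coordinates. Write $z_j=\chi_js^{a_j}$ with $\chi_j\in L_0$. Impose these relations on $S[L_0][s]$, and argue as in Lemma~\ref{Lblowup}.
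\end{proof}

\begin{lemma}\label{Lungrade}
Let $A$ be a graded chart, and fix finitely many elements of $V$ that are Laurent monomials in its $t_i$. There is a chart containing the degree zero part $A_0$, with first $r$ parameters $s_i$, in which these elements and all degree zero monomials in the $t_i$ are monomials in the $s_i$. Those of positive value are divisible by $s_1\cdots s_r$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Lblowup} with $\alpha_j=v(x_j)$. Now every nonzero homogeneous element of $A/(t)$ has the degree of a unit, so we may take the $x_j$ of degree zero. Let $L\subset\Z^r$ be the subgroup, of finite index, of those $a$ for which $t^a$ has the degree of a unit. Choose units $\epsilon_a$, multiplicatively in $a\in L$, with $\epsilon_at^a$ of degree zero. The local ring $A_0$ is a model. Its maximal ideal is generated by the $x_j$ and the $\epsilon_at^a$ for $0\neq a\in L\cap\mathbb N^r$.

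Apply Perron's lemma to generators of this monoid and to the exponents of the fixed elements. We get a basis $a_i$ of $L$; put $s_i=\epsilon_{a_i}t^{a_i}$. The center of $v$ on $A_0[s]$ is generated by the $r+\delta$ elements $s_i,x_j$. Its local ring is the required chart.
\end{proof}

\section{Polynomials in two variables}\label{Spoly}
In this section $A$ is a graded chart with $\delta=2$, and $S=A/(t)$. We study two problems together.
\begin{itemize}
\item In \emph{Problem I}, $u\in S$ is nonzero and homogeneous, and $I(u)=(u)$.
\item In \emph{Problem II}, $W=k$, and $u\in S$ is homogeneous of degree in $pM$ and is not a $p$th power. We may subtract $p$th powers from $u$. The ideal $I(u)$ is generated by the coefficients of $du\in\Omega_{S/k}$.
\end{itemize}
The sign $\equiv$ means equality in Problem I, and equality modulo $p$th powers in Problem II. Let $\mu$ be the order of $I(u)$ at $\m$. We assume $\mu>0$.

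\subsection{Presentations}
Give homogeneous parameters $x,y$ of $S$ the weights $\sigma\ge1$ and $1$. Write $N$ for the weight of $u$, and $U_0\in\kappa[x,y]$ for its initial form. In Problem II, lift a $p$-basis of $\kappa$ to units $z_i$, and give the basis $dx,dy,dz_i$ the weights $\sigma,1,0$. Since $du\ne0$, we can subtract $p$th powers until $U_0$ is not a $p$th power, and we always do so. Then $N$ is the weight of $du$, and $dU_0$ is its initial form.

\begin{defn}
If $\sigma>1$, we say that $U_0$ has type A, B or C if its term of highest degree in $x$ is as follows, with $c\in\kappa^\times$. Types A and B occur only in Problem II.
\begin{itemize}
\item[A:] $cx^\mu$, where $p\mid\mu$ and $c\notin\kappa^p$.
\item[B:] $cyx^\mu$, where $p\mid\mu$.
\item[C:] $cx^\mu$ in Problem I; $cx^{\mu+1}$ with $p\nmid\mu+1$ in Problem II.
\end{itemize}
A polynomial with leading term $\ell(y)x^n$ in $x$ is \emph{pure} if it is $\equiv\ell(y)(x-h(y))^n$ for some polynomial $h$.

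If $\sigma=1$, then $N$ is $\mu$ or $\mu+1$. Let $\mathcal P$ consist of $U_0$ in Problem I, and of the coefficients of degree $\mu$ of $dU_0$ in Problem II. We say that $U_0$ has type $\mathrm H_{N-\mu}$ if the members of $\mathcal P$ are not all multiples of the $\mu$th power of a single linear form.

A \emph{presentation} of $u$ is a choice of $(x,y,\sigma)$ for which $U_0$ has type H, or has type A, B or C and is not pure. We call $u$ \emph{degenerate} if, for arbitrarily large $\sigma$ and suitable $x,y$, the form $U_0$ is a single term of type A, B or C. Such choices are called degenerate presentations.
\end{defn}

\begin{lemma}\label{Lpres}
Either $u$ is degenerate, or it has a presentation with $\sigma\in\frac1{(\mu+1)!}\Z$.
\end{lemma}
\begin{proof}
Start with $\sigma=1$. If the type is not H, choose $x$ with $\mathcal P\subset\kappa x^\mu$. If $N=\mu$ in Problem II, then $U_0\in\kappa[x^p,y^p]$. So $N=\mu$ gives $U_0\equiv cx^\mu$ in both problems. If $N=\mu+1$, Euler's formula gives $(\mu+1)U_0=x^\mu(ax+by)\ne0$. Then either $U_0=cx^{\mu+1}$ with $p\nmid\mu+1$, or we can arrange $U_0=cyx^\mu$, and $\mathcal P\subset\kappa x^\mu$ forces $p\mid\mu$.

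Now raise $\sigma$ until another term enters $U_0$. If $U_0$ is then pure, change $x$ (and subtract a $p$th power in Problem II) to make it a single term, and continue. The changes are homogeneous, because factors of homogeneous polynomials are homogeneous. The values of $\sigma$ that occur lie in $\frac1{(\mu+1)!}\Z$.
\end{proof}

Call a presentation of type A \emph{terminal} if $\sigma<2$, or if $\sigma=2$ and $x^{\mu-1}y^2$ occurs in $U_0$. We assign levels as follows.
\[
\begin{array}{c|c|c|c|c|c}
\text{type}&\mathrm H_0&\text{terminal A}&\mathrm H_1&\text{B, other A}&\mathrm C\\\hline
\text{level}&0&1&2&3&4
\end{array}
\]
Listing the monomials of degree at most $\mu+1$ and weight at least $N$ shows that
\begin{equation}\label{Edir}
I(u)\subset(x^\mu)+\m^{\mu+1}\qquad\text{at levels 3 and 4.}
\end{equation}

\subsection{Transitions}
Put $\kappa'=\kappa(T_1,\dots,T_r)$ and $D=\kappa'[y]$.

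\begin{defn}\label{Dtrans}
A \emph{transition} from a presentation consists of a polynomial $U\in\kappa[T][x,y]$ equal to $U_0$ plus terms of lower weight in $x,y$, a closed point $\xi\in\mathbb A^2_{\kappa'}$, and a presentation $(x',y',\sigma')$ of $U$ at $\xi$. If the source is degenerate, we require that $y(\xi)=0$ and that $U$ and $U_0$ have the same leading coefficient in $x$. The transition is \emph{trivial} if
\[
U\equiv U_0(x-h,\,y-y_0),\qquad \xi=(x-h,\,y-y_0),
\]
for some $y_0\in\kappa'$ and $h\in D$ with $\deg h<\sigma$.
\end{defn}

\begin{prop}\label{Pgame}\hfill
\begin{enumerate}[\upshape(i)]
\item There is no infinite sequence of nontrivial transitions.
\item In a trivial transition, $y_0\in\kappa[T]$ and $h\in\kappa[T][y]$.
\end{enumerate}
\end{prop}

We first collect some facts about the line. Let $\varphi\in D$ be irreducible of degree $m$. For a differential form $\Theta$ on $D$ over $k$, define its \emph{degree} by giving $y$ and $dy$ degree $1$. Define $\ord\Theta$ at $\varphi$ by giving $\varphi$ and $d\varphi$ order $1$, and giving order $0$ to the differentials of lifts of a $p$-basis of $D/\varphi$. For $\Theta\ne0$ we have:
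\begin{enumerate}[(a)]
\item if $m=1$, then $\ord\Theta\le\deg\Theta$;
\item $\varphi^{\ord\Theta-1}$ divides $\Theta$ when $\ord\Theta\geq1$, and if $\varphi^n$ divides $\Theta$, then $mn\le\deg\Theta$;
\item if $\Theta=db$ with $b\in D$, and $\ord\Theta\ge n$ with $p\mid n$, then $\varphi^n$ divides $\Theta$.
\end{enumerate}
Fact (c) holds because $b$ is a $p$th power modulo $\varphi^n$.

\begin{lemma}\label{Lmonic}
Let $P\in D[x]$ be monic of degree $\mu$, of weighted degree at most $\mu\sigma$, and not of the form $(x-h_0)^\mu$ with $h_0\in D$. Suppose $P$ has weight at least $\mu\sigma'$ when $x-h$ and $\varphi$ are given weights $\sigma'\ge1$ and $1$. If $m=1$, then $\sigma'\le\sigma$. In general $m\lfloor\sigma'\rfloor\le\sigma$, so $\sigma'<\sigma$ if $m\ge2$.
\end{lemma}
\begin{proof}
Suppose the roots $\rho_i$ of $P$ are not all equal. Let $\Theta$ be a nonzero coefficient of $\prod_{i,j}(Z-\rho_i+\rho_j)$, say that of $Z^{\mu^2-n}$ with $n\ge1$. Then $\deg\Theta\le n\sigma$ and $\ord\Theta\ge n\sigma'$, so $m\sigma'\le\sigma$.

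Otherwise $P=(x^q-b)^{\mu/q}$, where $q\ge p$ is a power of $p$ and $b\in D\setminus D^p$. Put $\Theta=db$. Then $\deg\Theta\le q\sigma$ and $\ord\Theta\ge q\sigma'$. Apply (a), or apply (b) and (c) with $n=q\lfloor\sigma'\rfloor$.
\end{proof}

We call $\Theta$ a \emph{witness}. Further witnesses appear below. None of them changes under $x\mapsto x+h(y)$.

\subsection{Proof of Proposition~\ref{Pgame}}
In Steps 1 and 2 we find in $I(U)$ a polynomial that is monic of degree $\mu$ in some coordinate. So $\mu$ cannot increase, and for (i) we need only consider transitions that preserve $\mu$. We show that the level cannot increase, and that each level is eventually left. Primes denote the data of the target.

\subsubsection*{Step 1: sources of type H}
Each nonzero member of $\mathcal P$ is the top form of a polynomial of degree $\mu$ in $I(U)$, namely $U$ or a partial derivative of $U$. That polynomial is monic after a linear change over $\kappa'$. If $\xi$ is not rational, Lemma~\ref{Lmonic} with $\sigma=\sigma'=1$ shows that it is a multiple of $L^\mu$, where $L$ is a rational line through $\xi$. There is at most one such line, which contradicts type H.

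So $\xi$ is rational, and these polynomials are the translates to $\xi$ of their top forms. By \eqref{Edir} the target has level at most $2$. If $U$ has order $N$ at $\xi$, up to $\equiv$, the transition is trivial. This happens if the source has type $\mathrm H_0$ or the target has type $\mathrm H_1$. So a nontrivial transition lowers the level.

\subsubsection*{Step 2: coordinates at $\xi$}
From now on $\sigma>1$. The ideal $I(U)$ contains a polynomial that is monic of degree $\mu$ in $x$: up to a constant, it is $U$ in Problem I, and $\partial_{z_i}U$, $\partial_yU$, $\partial_xU$ for types A, B, C in Problem II. As it has order $\mu$ at $\xi$, we get $\xi=(x-h,\varphi)$, with $h\in D$ and $\varphi\in D$ irreducible of some degree $m$.

If the target has level 3 or 4, then \eqref{Edir} shows that $x',\varphi$ are parameters at $\xi$. Whenever this holds, we can choose $h$ congruent to $x$ modulo $x'$ and a high power of $\varphi$. The weights of the target are then those given by $x-h$ and $\varphi$.

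Suppose also that $m=1$, $\sigma'=\sigma$ and $N'=N$. We may take $\deg h<\sigma$. In the coordinates $x-h,\varphi$, the polynomial $U$ has weighted degree $N$ and, up to $\equiv$, weight $N$. So the transition is trivial.

If $U$ is pure, the source is degenerate and the transition is trivial. So assume that $U$ is not pure. The estimates below then bound $\sigma'$, so a target of the same level is not degenerate. By Lemma~\ref{Lpres}, $\sigma$ cannot decrease forever.

\subsubsection*{Step 3: level 4}
Let source and target have type C. We claim that $\sigma'\le\sigma$, strictly if $m\ge2$. In Problem I this is Lemma~\ref{Lmonic}. In Problem II the lemma applies to $\partial_xU$, unless this is a multiple of some $(x-h)^\mu$. In that case we may use this $h$, and
\[
U=c(x-h)^{\mu+1}+\sum_{p\mid i}a_i(x-h)^i .
\]
Some $\Theta=da_i$ is nonzero. With $j=\mu+1-i$ we have $\deg a_i\le j\sigma$ and $n:=\ord\Theta\ge j\sigma'>1$. If $m=1$, use (a). If $m\ge2$, then $2(n-1)\le\deg a_i$, so $n<\deg a_i$ unless $n=\deg a_i=2$. In this last case $\varphi\mid da_i$ forces $\partial_ya_i=0$, so $p=2$, and (c) gives a contradiction.

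\subsubsection*{Step 4: estimates for types A and B}
Put $e=0$ for type A and $e=1$ for type B, so that $N=\mu\sigma+e$. Write
\[
U=\ell x^\mu+\sum_{j=1}^\mu a_jx^{\mu-j},\qquad\deg\ell=e,\quad\deg a_j\le e+j\sigma .
\]
The form $d\ell$ vanishes nowhere, so $\ord d\ell\le1$. If $e=0$ and $\ord d\ell=1$, then $\ell$ becomes a $p$th power in $D/\varphi$, so $p\mid m$.

Write $dU=\partial_xU\,d(x-h)+\sum_j\omega_j(x-h)^{\mu-j}$, with $\omega_j$ a form on $D$. Then $\omega_0=d\ell$. Hence the target is not of type C, and $\ord d\ell=1$ if it is of type B. If $\ord d\ell=0$, the target has type $\mathrm H_0$ or A, and in the latter case $x',\varphi$ are parameters.

Suppose now that the target has type A or B, and that $x',\varphi$ are parameters. Then $\ord d\ell=e'$ and $\ord\omega_j\ge e'+j\sigma'$. There are three cases.

\emph{Case 1: $\partial_xU\ne0$.} Let $j$ be least with $p\nmid j$ and $a_j\neq0$, and put $\Theta=a_j$. Up to a unit this is the leading coefficient of $\partial_xU$, so
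\begin{equation}\label{E1}
e'+j\sigma'\le\ord\Theta\le(e+j\sigma)/m .
\end{equation}

\emph{Case 2: $\partial_xU=0$, and some $\Theta=da_j\wedge d\ell$ is nonzero.} Take $j$ least. Then $p\mid j$ and $\Theta=\omega_j\wedge d\ell$. So
\begin{equation}\label{E2}
2e'+j\sigma'\le\ord\Theta\le
\begin{cases}2e+j\sigma&m=1,\\ (2e+j\sigma)/m+1&m\ge2.\end{cases}
\end{equation}

\emph{Case 3: $dU=P\,d\ell$.} Here $P$ satisfies the hypotheses of Lemma~\ref{Lmonic}, and we take its witness.

\subsubsection*{Step 5: level 1}
Let the source be terminal, and suppose $m\ge2$. The coefficients of $dU$ have order at least $\mu$ at $\xi$. In Case 1 this gives $\varphi^{j+1}\mid\Theta$, so $\sigma>2$. In Case 2 it gives $\varphi^j\mid\Theta$, so $\sigma\ge2$. In Case 3, Lemma~\ref{Lmonic} gives $\sigma\ge2$. A terminal source with $\sigma=2$ is in Case 1, so all three are impossible.

Thus $m=1$ and $\ord d\ell=0$. By Steps 2 and 4, a nontrivial transition leads to type $\mathrm H_0$, or to type A with $\sigma'<\sigma$.

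\subsubsection*{Step 6: level 3}
Let source and target have level 3, and put $\Phi=\sigma+e\ge2$. We claim that $(\Phi,e)$ decreases lexicographically, with one possible exception.

If $m=1$, then $e'\le e$, and Step 4 gives $\sigma'\le\sigma+e-e'$. The claim follows from Step 2. Let $m\ge2$. In Cases 1 and 2 with $e'=0$, we get $\sigma'\le(\sigma+e+1)/2<\Phi$. In Cases 1 and 2 with $e'=1$, we get $\sigma'\le\sigma/2$, so $\Phi'<2\sigma'\le\sigma$. In Case 3 we have $\sigma'<\sigma$.

So the claim can fail only in Case 3, with $e=0$, $e'=1$ and $\sigma\le\sigma'+1$. Then $p\mid m$ and $m\lfloor\sigma'\rfloor\le\sigma'+1$, so $m=p=2$ and $\sigma'<2$. Since $2\sigma'>\sigma$, we have $P=(x^q-b)^{\mu/q}$. By (b), $2(q\sigma'-1)\le q(\sigma'+1)$. Thus $\sigma'\le3/2$ if $q\ge4$. If $q=2$, then $\ord db\le3$ by (c), and again $\sigma'\le3/2$. Also, the initial form of the target is itself in Case 3.

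We show that level 3 is left after such a transition. While the type remains B, the number $\sigma$ decreases. For each of these sources, either $\sigma<3/2$ or $U_0$ is in Case 3. So $\deg\Theta<1+3j/2$ in Case 1, and $\deg\Theta<2+3j/2$ in Case 2. Consider the first transition to type A, and suppose that $\sigma'\ge2$. By the estimates above, $m=1$ and we are not in Case 3, so $2j\le\ord\Theta\le\deg\Theta$. In Case 1 this forces $j=1$ and $\ord\Theta=\sigma'=2$, and the target is terminal. In Case 2 it forces $j=2$, $\sigma'=2$ and $\ord\Theta=4$, so the initial form of the target is not in Case 3. A further nontrivial transition within level 3 would then make $\Phi<2$, which is impossible. This proves (i).

\subsubsection*{Step 7: integrality}
Consider a trivial transition. In type H, the translates of the members of $\mathcal P$ by $(h,y_0)$ have coefficients in $\kappa[T]$. If $(h,y_0)$ had a pole along a prime divisor of $\kappa[T]$, its leading part would be a nonzero translation fixing every member of $\mathcal P$. These would then be multiples of one $L^\mu$, with $L$ defined over $\ol\kappa$. Since they are not so over $\kappa$, we may assume $L=x-\lambda y$ with $\lambda\notin\kappa$. Then $h-\lambda y_0$ is integral over $\kappa[T]$, so it lies in $\kappa(\lambda)[T]$. Hence $h,y_0\in\kappa[T]$ after all.

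Let $\sigma>1$. For a degenerate source, $y_0=0$. Otherwise the witness of $U$ has coefficients in $\kappa[T][y]$, and is the translate by $y_0$ of the witness of $U_0$. The latter is defined over $\kappa$ and is homogeneous of degree at least $2$. So some coefficient of the witness of $U$ is $c(y-y_0)^n$, with $c\in\kappa^\times$ and $n\ge1$. Thus $y_0\in\kappa[T]$.

In type C, setting $x=0$ in $U$ or $\partial_xU$ now gives a monic equation for $h$ over $\kappa[T][y]$. In types A and B, suppose $h$ has a pole along a prime divisor of $\kappa[T]$. The pole lies on $T_1\cdots T_r=0$ or off it. We only need, and from now on only consider, transitions that are homogeneous for the grading of Lemma~\ref{Lblowup}. For these, $h$ is determined by homogeneous data, so its coefficients are Laurent monomials in $T$, and the divisor is some $T_i=0$. Along it, the leading coefficient of $U_0(-h,y-y_0)$ is a nonzero $p$th power times $c$ in type A, and times $c(y-\ol y_0)$ in type B. This is not a $p$th power. But $U_0(-h,y-y_0)\equiv U(0,y)\in\kappa[T][y]$, a contradiction. \qed

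\begin{remark}\label{Rone}
For $\delta=1$ the same statements hold with $y$ deleted. Only types A and C occur. A point where $\mu$ is preserved is rational, and the transition is then trivial or goes from C to A. Step 7 is unchanged.
\end{remark}

\section{Monomialization and uniformization in characteristic $p$}\label{Smono}
From now on $\delta\le2$.

\subsection{Maximal blowups}
\begin{prop}\label{Pmono}
Suppose $F$ has a chart $S$.
\begin{enumerate}[\upshape(i)]
\item Given finitely many nonzero elements of $V$, there is a chart $S'\supset S$ in which they are monomials in the $t'_i$, divisible by $t'_1\cdots t'_r$ if their value is positive. Moreover, every element of $S'$ is a quotient $a/b$ with $a,b\in S$ and $b$ a monomial in the $t'_i$.
\item If $W=k$, every finite purely inseparable extension of $F$ has a chart.
\end{enumerate}
\end{prop}
\begin{proof}
For (i), Lemma~\ref{Lungrade} reduces us to making one nonzero $g\in S$ a monomial in the $t_i$, starting from a graded chart $A\supset S$. Lemma~\ref{Lblowup} with $\alpha=0$ gives $g=t^{pe}u$ with $u\notin(t)$.

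For (ii) it suffices to treat $F(g^{1/p})$, where $g\in S\setminus S^p$. Take $\alpha=0$, and subtract $p$th powers from $g$ until its initial form is not a $p$th power. This ends, because the weights lie in a discrete set and are bounded by those of the coefficients of $dg$ in $\Omega(\log t)$. Lemma~\ref{Lblowup} then gives $g-h^p=t^{pe}u$, where $u$ is not a $p$th power modulo $(t)$.

So $\ol u=u\bmod(t)$ is as in Problem I or II. We claim that further blowups give $\mu=0$. This is automatic if $\delta=0$. We write the argument for $\delta=2$, and use Remark~\ref{Rone} if $\delta=1$.

Choose a presentation of $\ol u$. Consider all homogeneous lifts $x,y\in A$ of its parameters. In Problem II, also allow $u$ to change by homogeneous $p$th powers from $(t)$. Let $w_\tau$ be the monomial valuation with weights $v(t_i),\sigma\tau,\tau$. Call $\tau>0$ \emph{admissible} for these choices if
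\[
v(x)\ge\sigma\tau,\qquad v(y)\ge\tau,\qquad w_\tau(u)\ge N\tau .
\]
Small $\tau$ are admissible. Let $J$ be $(u)$ in Problem I, and the ideal of coefficients of $du$ in $\Omega_A(\log t)$ in Problem II. It is nonzero and independent of the choices. For admissible $\tau$ we have
\[
v(J)\ge w_\tau(J)\ge\sigma\tau,
\]
since $N\ge\sigma$ in Problem I and $N-\sigma\ge\sigma$ in Problem II.

For fixed choices, the largest admissible $\tau$ is $v(x)/\sigma$, $v(y)$, or some $v(t^a)/(N-i\sigma-j)$. The values of homogeneous elements of $A$ form a closed discrete set, because each $A/\m^n$ has finite graded length. So there is a largest admissible $\tau$ over all choices. Fix choices attaining it. If $\ol u$ is degenerate, we first take $\sigma$ so large that $\tau<v(\m)$.

Apply Lemma~\ref{Lblowup} to $w_\tau$. The new $\ol u$ is $U=\ini_{w_\tau}(u)$, and the new center is a closed point $\xi$ of $\mathbb A^2_{\kappa'}$. If $\mu$ is still positive, this is a homogeneous transition; the extra conditions for a degenerate source follow from $\tau<v(\m)$.

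Suppose it is trivial. By Proposition~\ref{Pgame}(ii), the homogeneous elements $y_0$ and $h$ involve no negative powers of $T$. So they lift to $(t)\subset A$, as does the $p$th root of $U-U_0(x-h,y-y_0)$ in Problem II. Correct $x,y,u$ by these lifts. Then $v(x)>\sigma\tau$, $v(y)>\tau$, and $\ini_{w_\tau}(u)=U_0(x,y)$. So a larger $\tau$ is admissible, a contradiction. Proposition~\ref{Pgame}(i) now proves the claim.

When $\mu=0$ in Problem I, $u$ is a unit. In Problem II, $d\ol u$ does not vanish at the center, so $(A/(t))[\ol u^{1/p}]$ is regular there. Thus $A[u^{1/p}]$ is a graded chart of $F(g^{1/p})$, and Lemma~\ref{Lungrade} applies.

Finally, at each stage of (i), every homogeneous element has the form $\chi a/b$, with $\chi\in M$ and $a,b\in S$, where $\chi$ and $b$ are Laurent monomials in the current $t_i$. This property is preserved by Lemmas~\ref{Lblowup} and \ref{Lungrade}, and it gives the last assertion of (i).
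\end{proof}

\subsection{Henselization}
The descent in the next lemma follows the method of \cite[\S9]{CP08}.

\begin{lemma}\label{Lhensel}
Let $F_1\subset F^h$ be finite over $F$. Then $F$ has a chart if and only if $F_1$ does.
\end{lemma}
\begin{proof}
We have $F_1=F(z)$, where $v(z)>0$ and $z$ is a root of a monic polynomial over $V$ whose reduction has a simple root at $0$. Let $R$ be a normal model of $F$ containing its coefficients, and let $R_1$ be the localization of $R[z]$ at the center. Then $R\to R_1$ is essentially \'etale and induces an isomorphism of completions. If $F$ has a chart, Proposition~\ref{Pmono} lets us take $R$ to be one, and then $R_1$ is a chart.

Conversely, let $S$ be a chart of $F_1$. We may assume that $S\supset R_1$, so $S$ is a localization of some $R_1[a_1/h,\dots,a_n/h]$. Apply Proposition~\ref{Pmono}(i) to $h$ and to generators of $\m_{R_1}$. In the resulting chart $S'$, the ideal $\m_{R_1}$ lies in $(t_1\cdots t_r)$. Every element of $S'$ is $a/b$, with $a,b\in R_1$ and $b$ a monomial in the $t_i$. Approximating $a$ and $b$ by elements of $R$, we see that $F\cap S'$ surjects onto $S'/(t_1\cdots t_r)^2$.

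So there is a normal model $R'\subset S'$ of $F$ with the same residue field as $S'$, containing generators of $\m_{S'}$, among them unit multiples of the $t_i$. The map $\widehat{R'}\to\widehat{S'}$ is a surjection of domains of the same dimension, hence an isomorphism. So $R'$ is a chart.
\end{proof}

\subsection{Characteristic $p$}
We use two published results. By \cite[Theorem 1.1]{KK}, a function field over a perfect field with $\delta=0$ has a chart. By \cite[\S3.2]{Tem}, a point of type 1 or 4 on a smooth Berkovich curve over a perfect complete field of characteristic $p$ has a neighborhood isomorphic to a disc over a finite extension of that field.

\begin{theorem}\label{Tcharp}
If $W=k$ and $\delta\le2$, then $F$ has a chart.
\end{theorem}
\begin{proof}
Write $P(F)$ for the henselization of the perfect closure of $F$. We claim that $P(F)=P(E_0(y_1,\dots,y_\delta))$ for a function field $E_0$ of transcendence defect zero and some elements $y_i$.

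For $\delta>0$, choose a function field $E\subset F$ of transcendence defect $\delta-1$ with $\trdeg(F/E)=1$. The valuation on $L=F\cdot P(E)$ is a point of type 1 or 4 on a curve over the completion of $P(E)$. By \cite{Tem} and Krasner's lemma, $E'(y)$ is dense in $\widehat L$ for a finite extension $E'/P(E)$ and a coordinate $y$ on a disc. We may approximate $y$ by an element of $L$ that is still a coordinate, hence separating. A henselization is separably closed in the completion, so $E'\subset L^h$ and $L^h=E'(y)^h$. Now $E'=P(E_1)$ for a finite extension $E_1/E$, and the claim follows by induction.

We may assume $v(y_i)\ge0$. Adjoining the $y_i$ to a chart of $E_0$ gives a chart of $E_2=E_0(y_1,\dots,y_\delta)$. For a large power $q$ of $p$, the field $E_3=E_2F^q$ lies in $E_2^h$, so it has a chart by Lemma~\ref{Lhensel}. For a large power $q'$, the isomorphic field $E_3^{q'}$ lies in $F^h$. Its purely inseparable extension $FE_3^{q'}$ has a chart by Proposition~\ref{Pmono}(ii). Apply Lemma~\ref{Lhensel} again.
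\end{proof}

\section{Mixed characteristic}\label{Smixed}
Now $W$ is as in the introduction. Put $d=\trdeg(F/K)$ and normalize $v(p)=1$. Until \S\ref{Sfinal} we assume $r\ge2$, so that any lattice spanning $\Lambda$ is dense in $\mathbb R$.

\begin{theorem}\label{Tmixed}
Suppose $v$ has rank one, $r\ge2$ and $\delta\le2$. Then any finitely many nonzero elements of $V$ are monomials in the parameters $t_i$ of some chart of $F$.
\end{theorem}

We use Newton's lemma in the following form. Let a ring be henselian along an ideal $I$, and let $f$ be a square system of polynomials, or of restricted power series in the complete case. Let $\Delta$ be its Jacobian determinant at a point $z$. If $f(z)\in\Delta^2I$, then $f$ has a zero congruent to $z$ modulo $\Delta I$. Over a valuation ring, there is at most one zero $\tilde z$ with $v(\tilde z-z)>v(\Delta)$.

\subsection{Equations with a Jacobian of small value}
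\begin{prop}\label{Psmall}
Let $\varepsilon>0$. There is a tuple $x=(x',x'')$ in $V^h$, with $x'$ of length $d+1$, and a system $f$ of polynomials over $W$, as many as the entries of $x''$, such that:
\begin{enumerate}[\upshape(i)]
\item $f(x)=0$, and $\Delta=\det(\partial f/\partial X'')$ satisfies $v(\Delta(x))<\varepsilon$;
\item $F\subset K(x)$, and $Fv$ is algebraic over the field generated over $k$ by the residues of $x$;
\item $x$ has entries $u,t_1,\dots,t_r$ with $p=ut^a$ and $v(u)=0$, where the $v(t_i)$ form a positive basis of $\Lambda$ with sum less than $\varepsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\ol V$ be the valuation ring of an algebraic closure of $F^h$. We need three facts about differentials.

First, for an extension $V_1\subset V_2$ of valuation rings, $H_1(L_{V_2/V_1})$ is torsion-free \cite[Theorem 6.5.8]{GR}. In characteristic zero it therefore vanishes. So $\Omega_{V_1}\otimes V_2\to\Omega_{V_2}$ is injective, over any base ring.

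Second, the $p$-torsion of $\Omega_{\ol V/W}$ is cyclic. Indeed, it is a quotient of $H_1(L_{(\ol V/p)/k})$. This module is free of rank one, because $\ol V/p$ is the quotient of a perfect ring by a nonzerodivisor.

Third, suppose $cV^h\subset B\subset V^h$ for a subring $B$ and an element $c$ of the base ring. Then $y\mapsto c\,d(cy)$ is a derivation $V^h\to\Omega_B\otimes\ol V$ that restricts to $c^2d$ on $B$. So $c^2$ kills the kernel of $\Omega_B\otimes\ol V\to\Omega_{V^h}\otimes\ol V$.

Choose a transcendence basis of $F/K$ in $V$ that contains lifts of a transcendence basis of $Fv/k$, and $r-1$ elements of positive value whose values together with $1$ span $\Lambda$. It generates a subfield $E$, and the localized polynomial ring on it is a chart of $E$. By Proposition~\ref{Pmono} and Lemma~\ref{Lhensel}, the valuation ring $V_0$ of $E^h$ is a directed union of charts $A$ of finite extensions of $E$. An inclusion $A\subset A'$ of two of these is a generically \'etale local complete intersection map, so $H_1(L_{A'/A}\otimes\ol V)=0$. With the first fact, this shows that
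\begin{equation}\label{Einj}
\Omega_{A/W}\otimes\ol V\longrightarrow\Omega_{\ol V/W}\quad\text{is injective.}
\end{equation}

Let $n=[F^h:E^h]+1$, and take $c\in V_0$ with $0<3nv(c)<\min(\varepsilon,1)$. The separable extension $F^h/E^h$ has bases that are arbitrarily close to orthonormal. So there are $y_1,\dots,y_n\in V^h$, including a generator of $F/E$, such that $B=V_0[y]$ contains $cV^h$. Write $\Omega_{B/V_0}\otimes\ol V=\ol V^n/N$, where $N$ is spanned by the gradients of the relations among the $y_i$. Choose $n$ relations $g_i$ whose Jacobian determinant has value within $v(c)$ of the infimum. By Cramer's rule, their gradients span a submodule $N_0\supset cN$.

Choose a chart $A\subset V_0$ containing the coefficients of the $g_i$, with parameters as in (iii). This is possible by Proposition~\ref{Pmono}(i), applied also to $p$ and $c$. Put $R=A[Y]/(g)$ and $\mathcal M=\Omega_{R/W}\otimes\ol V$. There is an exact sequence
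\[
\Omega_{A/W}\otimes\ol V\to\mathcal M\to\ol V^n/N_0\to0 .
\]
Suppose $\omega\in\mathcal M$ maps to zero in $\Omega_{\ol V/W}$. By the first and third facts over $V_0$, its image in $\ol V^n/N_0$ is killed by $c^3$. Then \eqref{Einj} gives $c^3\omega=0$.

The module $\mathcal M$ has rank $d$. It has at most $d+1+n$ generators, since $A$ is regular and $k$ is perfect. So its torsion is a sum of at most $n+1$ modules $\ol V/(c_i)$. Suppose two of the $c_i$ have value greater than $3v(c)$. Then $\mathcal M$ contains $(\ol V/\pi)^2$ for some $\pi$ with $3v(c)<v(\pi)\le1$. By the second fact, the image in $\Omega_{\ol V/W}$ of one basis vector is a multiple of the image of the other. This gives an element of the kernel that $c^3$ does not kill, a contradiction.

Hence the Fitting ideal $\mathrm{Fitt}_{d+1}(\mathcal M)$ has value at most $3nv(c)<\varepsilon$. Present $R$ as a localization of a finitely generated $W$-algebra, with $u$ and the $t_i$ among the generators. Let $x$ be the image of the generators in $V^h$. A Jacobian minor generating this Fitting ideal gives $f$ and the splitting $x=(x',x'')$.
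\end{proof}

\subsection{A chart on the tilt}\label{Stilt}
Fix $\varepsilon\in\Q_{>0}$ so small that $\theta=7(d+1)\varepsilon$ satisfies $(d+3)\theta<1/4$. Take $x$ and $f$ from Proposition~\ref{Psmall}. Let $C$ be the completion of an algebraic closure of $F^h$, and let $C^\flat$ be its tilt \cite[\S3]{Sch}. This is a complete algebraically closed extension of $k$ with value group $\Lambda$. There is a $k$-isomorphism $\OO_C/p\cong\OO_{C^\flat}/p^\flat$ preserving values less than $1$. Lift $x\bmod p$ to a tuple $x^\flat$ in $\OO_{C^\flat}$, and write $\ol f=f\bmod p$.

By Newton's lemma, the system $\ol f=0$ has a solution
\[
P(T)=(x'^\flat+T,\ X''(T)),\qquad T=(T_1,\dots,T_{d+1}),
\]
in power series converging for $v(T_i)\ge4\varepsilon$. For points $c,\tilde c$ of this polydisc,
\begin{equation}\label{ELip}
v(P(c)-x^\flat)\ge3\varepsilon,\qquad v(P(c)-P(\tilde c))\ge v(c-\tilde c)-\varepsilon .
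\end{equation}
Moreover, $P(c)$ is the only solution with $X'=x'^\flat+c$ that satisfies the first inequality.

Give the $T_i$ real values $\gamma_i\in(5\varepsilon,6\varepsilon)$ that are linearly independent over $\Q$ modulo $\Lambda$. The entries $X$ of $P(T)$ generate a valued function field $F^\flat$ over $k$, which is finite and separable over $k(X')$. By \eqref{ELip} and Proposition~\ref{Psmall}(ii), (iii), its transcendence defect is at most $\delta$.

Apply Theorem~\ref{Tcharp} and Proposition~\ref{Pmono}(i). We obtain a smooth affine $k$-variety $Y$ with function field $F^\flat$, on which the valuation has a center and the entries of $X$ are regular. It has \'etale coordinates $y_1,\dots,y_{d+1}$. The first $r'\geq r$ of these have positive values, and the $t_i$ and $\Delta$ are monomials in them.

Let $J=\det(\partial X'/\partial y)$. The derivations $T_i\partial/\partial T_i$ do not decrease values, and $\det(T_i\,\partial y_j/\partial T_i)=T_1\cdots T_{d+1}/J$. Therefore
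\begin{equation}\label{EJ}
v(J)+\sum_jv(y_j)\le\sum_i\gamma_i<\the\numexpr6\relax(d+1)\varepsilon<\theta .
\end{equation}

Each nonzero element of $F^\flat$ is a quotient of two convergent series in $T$. Each such series has a unique dominant term at $\gamma$, which remains dominant near $\gamma$. Apply this to $J$, the $y_j$, and generators of $\OO(Y)$. If the vector $(v(c_i))$ is close enough to $\gamma$, then $P(c)$ lifts to a point of $Y(\OO_{C^\flat})$ at which
\begin{equation}\label{Egood}
v(X-x^\flat)\ge3\varepsilon,\qquad v(J)<\theta,\qquad0<v(y_j)<\theta\quad(j\le r').
\end{equation}
Call a point \emph{good} if it satisfies \eqref{Egood}. Since $r\ge2$, we can choose $b_i\in\Z^r$ such that the values $v(t^{b_i})\in(5\varepsilon,6\varepsilon)$ are this close to $\gamma$. Put
\[
\Psi=X'-(t^{b_1},\dots,t^{b_{d+1}}).
\]

\begin{lemma}\label{Lunique}
There is exactly one good point $Q\in Y(\OO_{C^\flat})$ with $\Psi(Q)=x'^\flat$. At every good point, $\det(\partial\Psi/\partial y)$ has value $v(J)$.
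\end{lemma}
\begin{proof}
A good solution lies over $P(c)$, where $c$ is a fixed point of the map $c\mapsto(t(P(c))^{b_i})_i$ on the set defined by $v(c_i)=v(t^{b_i})$. By \eqref{ELip}, this map raises the value of a difference by at least $3\varepsilon$. So it has a unique fixed point, and $P(c)$ has a good lift. On the locus $J\Delta\ne0$, the map from $Y$ to $\{\ol f=0\}$ is \'etale and birational onto a component, hence an open immersion. So the lift is unique. Finally, the derivatives $\partial t^{b_i}/\partial X'_j$ have value at least $3\varepsilon$ at good points, which gives the last assertion.
\end{proof}

\subsection{Lifting the chart}
Lift $Y$ to an affine scheme $\mathcal Y$, \'etale over $W[y]$. Lift $X$ to functions $\tilde X$ on $\mathcal Y$. After shrinking $\mathcal Y$ away from its special fiber, we may take the lifts $\tilde t_i$ to be monomials in $y_1,\dots,y_{r'}$. Define $J$, $\Psi$, and good points of $\mathcal Y(\OO_C)$ by the same formulas, using $\tilde X$ and $x$.

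\begin{lemma}\label{Lpoint}
There is a good point $Q\in\mathcal Y(V^h)$ with $\Psi(Q)=x'$.
\end{lemma}
\begin{proof}
Let $Q_0$ be a good point over $\OO_C$ or $\OO_{C^\flat}$, and let $v(\pi)=\theta$. Near $Q_0$, the map $\Psi$ is given by restricted power series in $(y-y(Q_0))/\pi$ with integral coefficients. For points of $\mathcal Y$ and $Y$ that agree modulo $p$, these series agree modulo elements of value $1-\theta$. By Lemma~\ref{Lunique}, their Jacobian has value less than $(d+2)\theta<1/4$.

By smoothness and Newton's lemma, a good solution on either side is therefore congruent to one on the other side, modulo elements of value $1/2$. Two good solutions on the same side that are congruent in this sense are equal. So Lemma~\ref{Lunique} shows that there is exactly one good solution over $\OO_C$. It is an isolated solution, hence algebraic over $F^h$. The absolute Galois group of $F^h$ preserves values, so it fixes this solution.
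\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmixed}]
Let $\OO$ be the local ring of $\mathcal Y$ at the center of $Q$. Apply Lemma~\ref{Ltoric} to $\OO\to V^h$ and the parameters $p,y_1,\dots,y_{r'}$. Let $\Delta_0$ be the product of powers of the $y_j$ that equals $\Delta$ up to a unit on $Y$. We obtain a regular local ring $\mathcal S\to V^h$ with parameters $s_1,\dots,s_r$. Since $2v(\Delta_0)+\sum v(t_i)<3\varepsilon$, we can arrange that
\[
p\in\Delta_0^2I,\qquad\tilde t^{\,b_i}\in\Delta_0^2I,\qquad\text{where } I=\tilde t_1\cdots\tilde t_r\cdot(s_1,\dots,s_r).
\]
We have $f(\tilde X)\in p\OO$. So $f(\Psi,\tilde X'')\in\Delta_0^2I$, and $\Delta(\Psi,\tilde X'')$ is a unit times $\Delta_0$.

Replace $\mathcal S$ by a local \'etale neighborhood inside its henselization; it still maps to $V^h$. Newton's lemma then gives a tuple $Z=(\Psi,Z'')$ in $\mathcal S$ with $f(Z)=0$ and $Z\equiv\tilde X\bmod I$. Its image in $V^h$ has first part $x'$, and its second part differs from $x''$ by elements of value greater than $v(\Delta(x))$. So this image is $x$.

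Write $u(Z)$ and $t(Z)$ for the corresponding entries of $Z$, and put
\[
G=\frac{p-u(Z)\,t(Z)^a}{\tilde t^{\,a}}\in\mathcal S .
\]
It maps to zero in $V^h$, and $G\equiv p/\tilde t^{\,a}-\tilde u\bmod(s)$. Here $\tilde u\in\OO$, and $p/\tilde t^{\,a}$ is a unit of $\OO$ times an element $\chi$ of the lattice $L_0$ of Lemma~\ref{Ltoric}. The exponent of $p$ in $\chi$ is $1$, so $\chi$ is part of a basis of $L_0$. Thus $G,s_1,\dots,s_r$ are part of a regular system of parameters of $\mathcal S$.

The ring $S=\mathcal S/(G)$ is therefore regular, and its fraction field has transcendence degree $d$ over $K$. Its image in $V^h$ contains $x$, so $S\to V^h$ is injective and $F\subset\Frac(S)\subset F^h$. By Proposition~\ref{Psmall}(ii) and the dimension formula, $S$ is a chart. Now apply Lemma~\ref{Lhensel} and Proposition~\ref{Pmono}(i).
\end{proof}

\subsection{Valuations of arbitrary rank}\label{Sfinal}
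\begin{proof}[Proof of Theorem~\ref{Tintro}]
We prove the theorem together with its analogue for $W=k$, by induction on the rank. Suppose the rank is one. For $W=k$, use Theorem~\ref{Tcharp} and Proposition~\ref{Pmono}(i). In mixed characteristic with $r\ge2$, use Theorem~\ref{Tmixed}. If $r=1$, every model is dominated by one of dimension $1+\delta\le3$. This has a resolution, as does every reduced separated quasi-excellent scheme of dimension at most three \cite[Theorem 1.1]{CP19}.

For higher rank we follow \cite{NS}. Write $v$ as the composite of a valuation $v_1$ of rank one and a valuation $v_2$ on its residue field. Transcendence defects are nonnegative and add under composition, and they do not increase on passing to a subfield. So $v_1$ admits local uniformization, by the rank one case or, if it is trivial on $K$, by \cite{Zar}. By induction, so does the restriction of $v_2$ to any function field.

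Let $R$ be a model, and let $\mathfrak p$ be the center of $v_1$. We first make $R_{\mathfrak p}$ regular. For this, adjoin generators of a regular model for $v_1$, replacing any of negative $v$-value by its inverse. Next we make $R/\mathfrak p$ regular by adjoining lifts $a/b$, with $b\notin\mathfrak p$, of generators of a regular model for $v_2$. This does not change $R_{\mathfrak p}$.

Choose $y_1,\dots,y_n\in\mathfrak p$ forming a regular system of parameters of $R_{\mathfrak p}$, and $b\in R\setminus\mathfrak p$ with $b\mathfrak p\subset(y)$. In $R[y/b]$, the elements $y_i/b$ generate a prime of height $n$ with quotient $R/\mathfrak p$. So the local ring of $R[y/b]$ at the center of $v$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cfour}]
Here $\delta=4-r-\trdeg(Fv/k)$ and $r\ge1$. So $\delta\le2$ unless $r=1$ and $Fv$ is algebraic over $k$.
\end{proof}

\end{document}
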